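\documentclass[12pt]{amsart}

\usepackage[text={400pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Zd}{\mathbb{Z}^d}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ahom}{\overline{\mathbf{a}}}
\newcommand{\cu}{\square}
\newcommand{\ep}{\varepsilon}
\newcommand{\indc}{\mathbf{1}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\m}{\mathsf{m}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Homogenization up to the percolation threshold]{Subadditivity without ellipticity and homogenization up to the percolation threshold}
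\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider independent, identically distributed conductances on~$\Zd$, $d\geq3$, with an arbitrary law on~$[0,1]$. We prove that the energy of the cell problem converges to the homogenized coefficient at an algebraic rate, with an exponent and a prefactor which depend only on the dimension. The estimate is thus uniform in the ellipticity contrast and across the percolation transition. It implies that the effective conductivity of Bernoulli percolation is at most a positive power of~$p-p_c$, and that the random walk on critical percolation is subdiffusive by a power, in every dimension~$d\geq3$. The main step is a finite-size criterion: if the conductivity of one large cube is not smaller than a small negative power of its side length, then the percolation is supercritical, with a local uniqueness scale polynomial in that length. It is proved by cutting and reflecting the current lines of the cell problem.
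\end{abstract}

\keywords{stochastic homogenization, subadditivity, high contrast, percolation, conductivity exponent}
\subjclass[2020]{35B27, 60K35, 60K37, 82B43}

\maketitle

\section{Introduction}

The purpose of this paper is to prove a quantitative homogenization estimate in which no ellipticity constant appears. We show that the subadditive energy of an independent resistor network converges algebraically, uniformly over all laws of the conductances which are bounded by one. Since this class contains critical percolation, the estimate gives power-law bounds at the percolation threshold.

\subsection{Motivation and informal summary of results}
We study the equation
\begin{equation}\label{e.pde}
-\nabla\cdot(\a\nabla u)=0
\end{equation}
on subsets of~$\Zd$, where the conductances~$\a(e)\in[0,1]$ of the edges are independent and identically distributed. The behavior of~\eqref{e.pde} on the length scale~$R$ is summarized by the energy per unit volume~$\nu(\cu_R)$ of the solution with affine boundary data in a cube of side~$R$. This quantity, which goes back to Dal Maso and Modica~\cite{DM}, is subadditive and converges to the homogenized coefficient~$\ahom$.

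\smallskip

For coefficients with a finite ellipticity ratio~$\Lambda$, the speed of this convergence is well understood. After the early work of Yurinskii~\cite{Y} and the optimal estimates of Gloria and Otto~\cite{GO}, Armstrong and Smart~\cite{AS} placed subadditive quantities at the center of the quantitative theory and obtained a rate~$R^{-\alpha}$ with~$\alpha(d,\Lambda)>0$. Armstrong, Kuusi and Mourrat~\cite{AKM1} improved it to~$CR^{-\alpha}$ for every~$\alpha<1$, and then removed the boundary layer which prevents a better rate~\cite{AKM2}. The constants in these results depend on~$\Lambda$. They were extended to supercritical percolation by Armstrong and Dario~\cite{AD,D}, with constants which depend on~$p>p_c$; see also Gloria and Qi~\cite{GQ} for degenerate conductances under moment conditions.

\smallskip

The dependence of the constants on the law has since become a central question, because of its relation to critical phenomena. Armstrong and Kuusi~\cite{AK} showed that homogenization sets in by the scale~$\exp(C\log^2\Lambda)$, and Armstrong, Kuusi and Loher~\cite{AKL} have recently reduced this to a power of~$\Lambda$. These theorems apply to very general coefficient fields. For a network with conductances~$1$ and~$1/\Lambda$, however, they concern scales which diverge with~$\Lambda$, and they leave open what happens at the percolation threshold when~$\Lambda=\infty$.

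\smallskip

In that limit, $\a(e)$ equals one with probability~$p$ and zero otherwise. The conductivity~$\ahom(p)$ is predicted to vanish like a power of~$p-p_c$, and the random walk at~$p_c$ is predicted to be subdiffusive by a power~\cite{GAA}. Rigorous upper bounds on~$\ahom(p)$ have been obtained by comparing it with geometric quantities such as the density~$\theta(p)$ of the infinite cluster; see Chayes and Chayes~\cite{CC}. They give a power of~$p-p_c$ when~$d=2$, by planar crossing estimates~\cite{K1}, and when~$d\geq11$, by the lace expansion~\cite{FH}. Anomalous diffusion is known in the same two regimes~\cite{K2,KN}. For~$3\leq d\leq10$ we know of no power bound for either quantity. The theorem of Barsky, Grimmett and Newman~\cite{BGN} on half-spaces and that of Zhang~\cite{Z} on maximal flows indicate that there is no bulk transport at~$p_c$, but they give no rate.

\smallskip

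We prove that $|\E[\nu(\cu_R)]-\ahom|\leq CR^{-\alpha}$, where~$C$ and~$\alpha>0$ depend only on~$d\geq3$, and we deduce both power bounds. The proof is a dichotomy. If the energy is small on some mesoscopic scale, then it stays small by subadditivity, and there is nothing to prove. If it is not, then we show that the network is supercritical on a scale which is still mesoscopic. On larger scales it behaves like a uniformly elliptic one, with a contrast which is a small power of~$R$. The difficulty lies in the second alternative, since an energy of size~$L^{-\kappa}$ on the scale~$L$ says nothing, at first sight, about the probability of any connection being close to one.

\smallskip

The result has limitations. The exponent~$\alpha$ comes from an argument by contradiction, and we do not compute it. We use the independence and the lattice symmetries in an essential way. We also do not prove a lower bound for~$\ahom(p)$ by a power of~$p-p_c$.

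\subsection{Assumptions}
Throughout the paper, $d\geq3$. Under~$\P$, the conductances~$\a(e)$ of the nearest-neighbor edges of~$\Zd$ are independent, with a common law~$\m$ on~$[0,1]$. Nothing else is assumed about~$\m$. The \emph{Bernoulli case} is~$\m=p\delta_1+(1-p)\delta_0$. We then call an edge \emph{open} if~$\a(e)=1$, and we let~$p_c$ be the threshold for the existence of an infinite open cluster.

\subsection{Notation}
We write~$|x|$ for the supremum norm, which is used for distances and diameters, and~$|x|_2$ for the Euclidean norm. We set $B_r(x):=x+[-r,r]^d$, $B_r:=B_r(0)$ and~$H_t:=\{x\in\Zd:x_1=t\}$. Boxes are identified with their lattice points when convenient. An edge \emph{lies in} a subset of~$\R^d$ if its midpoint does, and a path lies in a set if all of its edges do. Thus a path which lies in~$\{x_1>0\}$ may begin on~$H_0$. Coordinates other than the first are called \emph{lateral}.

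For~$e=\{x,x+e_i\}$ we set~$\nabla u(e):=u(x+e_i)-u(x)$, and we write~$\ell_1(x):=x_1$. For a positive integer~$R$, let
\[
\cu_R:=\{0,\dots,R\}^d,\qquad \cu_R^\circ:=\{1,\dots,R-1\}^d,
\]
and let~$E_R$ be the set of edges~$\{x,x+e_i\}$ with~$x\in\{0,\dots,R-1\}^d$. The set~$E_R$ contains every edge which touches~$\cu_R^\circ$, and its translates by~$R\Zd$ partition the edges. Unless otherwise stated, $C$ and~$c$ denote positive constants which depend only on~$d$.

\subsection{The subadditive quantity and main results}
We define
\begin{equation}\label{e.defnu}
\nu(\cu_R):=\min\bigg\{R^{-d}\sum_{e\in E_R}\a(e)|\nabla u(e)|^2\,:\,u=\ell_1\ \mbox{on}\ \Zd\setminus\cu_R^\circ\bigg\}
\end{equation}
and~$\sigma_R:=\E[\nu(\cu_R)]$. Gluing minimizers in subcubes shows that
\begin{equation}\label{e.subadd}
\sigma_R\leq\sigma_L+dL/R\qquad\mbox{for all } 1\leq L\leq R.
\end{equation}
Hence the \emph{homogenized coefficient}
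\[
\ahom:=\lim_{R\to\infty}\sigma_R=\inf_{R}\sigma_R
\]
exists. By symmetry, the homogenized matrix is~$\ahom$ times the identity. When needed, we indicate the law by writing~$\ahom(\m)$, $\sigma_R(\a)$ or, in the Bernoulli case, $\ahom(p)$ and~$\sigma_R(p)$.

\begin{theorem}[Rate of convergence without ellipticity]\label{t.rate}
There exist~$\alpha(d)>0$ and~$C(d)<\infty$ such that, for every law~$\m$ on~$[0,1]$ and every~$R\geq1$,
\begin{equation}\label{e.rate}
0\leq\E[\nu(\cu_R)]-\ahom\leq CR^{-\alpha}
\end{equation}
and, for every~$t\geq0$,
\begin{equation}\label{e.tail}
\P\big[\,|\nu(\cu_R)-\ahom|>CR^{-\alpha}+t\,\big]\leq4\exp\big(-\tfrac1{16}R^{d-2}t^2\big).
\end{equation}
\end{theorem}

In particular, the relative error is small as soon as~$R$ exceeds a fixed power of~$1/\ahom$. Since~$\ahom\geq1/\Lambda$ for conductances in~$[1/\Lambda,1]$, this contains, for the present model, a bound on the homogenization scale which is polynomial in the contrast. It remains meaningful when the contrast is infinite.

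\smallskip

Let~$W_1$ denote the Wasserstein distance between laws on~$[0,1]$. Let~$X_t$ be the random walk started at the origin which jumps across each adjacent edge~$e$ at rate~$\a(e)$. We also write~$\E$ for the average over both the walk and the conductances.

\begin{theorem}[Power laws at the threshold]\label{t.power}
There exist~$\beta(d)>0$ and $C(d)<\infty$ such that, for all laws~$\m,\m'$ on~$[0,1]$ and all~$t\geq1$,
\begin{equation}\label{e.holder}
|\ahom(\m)-\ahom(\m')|\leq CW_1(\m,\m')^\beta
\end{equation}
and
\begin{equation}\label{e.msd}
0\leq\frac{\E[|X_t|_2^2]}{2dt}-\ahom\leq Ct^{-\beta}.
\end{equation}
In particular, for~$p,\ep\in[0,1]$,
\begin{equation}\label{e.twophase}
\ahom\big(p\delta_1+(1-p)\delta_\ep\big)\leq C\big((p-p_c)_++\ep\big)^\beta,
\end{equation}
and, for Bernoulli percolation at~$p=p_c$,
\begin{equation}\label{e.critical}
\sigma_R(p_c)\leq CR^{-\beta}\qquad\mbox{and}\qquad\E[|X_t|_2^2]\leq Ct^{1-\beta}.
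\end{equation}
\end{theorem}

Both theorems rest on the following statement about percolation. For~$\ell\in\N$, let~$\U_\ell(x)$ be the event that
\begin{enumerate}
\item[(U1)] $B_\ell(x)$ contains an open path of diameter at least~$\ell$, and
\item[(U2)] any two open paths in~$B_{4\ell}(x)$ of diameter at least~$\ell$ are connected by an open path in~$B_{7\ell}(x)$.
\end{enumerate}

\begin{theorem}[A finite-size criterion for conductivity]\label{t.criterion}
There exist $\kappa(d)\in(0,1)$ and~$L_0(d)<\infty$ such that the following holds in the Bernoulli case. If~$p\in[0,1]$ and the integer~$L\geq L_0$ satisfy~$\sigma_L(p)\geq L^{-\kappa}$, then, with~$\ell:=L^{7d^2}$,
\begin{equation}\label{e.criterion}
\P[\U_\ell(0)]\geq1-\exp\big(-L^{1/(100d)}\big).
\end{equation}
\end{theorem}

Local uniqueness events of this kind are the input of static renormalization for supercritical percolation. The scale on which they become likely plays the role of a correlation length. The known upper bound for the correlation length in terms of~$p$ is exponential in a power of~$1/(p-p_c)$; see Duminil-Copin, Kozma and Tassion~\cite{DKT}. Theorem~\ref{t.criterion} shows that the local uniqueness scale is at most a power of~$1/\ahom(p)$.

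\smallskip

Several devices in the proof are borrowed. Seeds and steering come from the dynamic renormalization of~\cite{BGN} and of Grimmett and Marstrand~\cite{GM}. The counting of mergers in Lemma~\ref{l.dense} is in the spirit of Burton and Keane~\cite{BK}. Reflections are combined with the FKG inequality as in Cerf~\cite{Ce}, and the passage from slabs to local uniqueness is classical~\cite{Pi,G}. Lemma~\ref{l.elliptic} is a version of Yurinskii's argument~\cite{Y}, and Lemma~\ref{l.conc} is related to the variance bounds of Benjamini and Rossignol~\cite{BR}.

\subsection{Outline of the paper}
Section~\ref{s.energy} collects two estimates on~$\nu$ which do not involve percolation: a concentration bound, and a rate of convergence whose dependence on the ellipticity is polynomial. Section~\ref{s.criterion}, which is the core of the paper, contains the proof of Theorem~\ref{t.criterion}. In Section~\ref{s.remove} we use the criterion to show that raising the smallest conductances has little effect on the energy, and we deduce Theorem~\ref{t.rate}. Theorem~\ref{t.power} is proved in Section~\ref{s.power}.

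\section{Two estimates on the energy}\label{s.energy}

Testing~\eqref{e.defnu} with~$\ell_1$ gives~$\nu(\cu_R)\leq1$ and~$\sigma_R\leq\E[\a(e)]$. By truncation, we may always choose a minimizer with~$0\leq u\leq R$ in~$\cu_R$, so that~$|\nabla u|\leq R$ on~$E_R$. If~$\nu'$ is the energy of a second field~$\a'$, it follows that
\begin{equation}\label{e.lip}
|\nu(\cu_R)-\nu'(\cu_R)|\leq R^{2-d}\sum_{e\in E_R}|\a(e)-\a'(e)|.
\end{equation}
The energy is also nondecreasing in each conductance.

\smallskip

We will use twice the convex distance inequality of Talagrand~\cite[Theorem~4.1.1]{T}. For an event~$A$ in a finite product of probability spaces, define
\[
d_A(\omega):=\sup\bigg\{\inf_{\omega'\in A}\sum_{e:\,\omega(e)\neq\omega'(e)}w(e)\,:\,w\geq0,\ \sum_ew(e)^2\leq1\bigg\}.
\]
The inequality states that, for every~$t\geq0$,
\begin{equation}\label{e.talagrand}
\P[A]\,\P[d_A\geq t]\leq\exp(-t^2/4).
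\end{equation}

\begin{lemma}\label{l.conc}
If~$M$ is a median of~$\nu(\cu_R)$, then, for every~$t>0$,
\[
\P[\,|\nu(\cu_R)-M|\geq t\,]\leq4\exp\big(-\tfrac1{16}R^{d-2}t^2\big).
\]
\end{lemma}
\begin{proof}
Let~$u,u'$ be minimizers for~$\a,\a'$, with energies~$\nu,\nu'$. Put~$j:=\a\nabla u$ and~$D:=\{e\in E_R:\a(e)\neq\a'(e)\}$. Testing the equation for~$u$ with~$u-u'$ gives
\[
R^d\nu=\sum_{E_R}j\,\nabla u'\leq\tfrac12R^d(\nu+\nu')+R\sum_D|j|.
\]
Since~$\sum_{E_R}j^2\leq R^d$, we deduce that~$d_{\{\nu\leq b\}}\geq\frac12tR^{d/2-1}$ on the event $\{\nu\geq b+t\}$. Apply~\eqref{e.talagrand} with~$b=M$ and with~$b=M-t$.
\end{proof}

The second estimate uses the massive corrector. Write~$\mathcal L:=-\nabla\cdot\a\nabla$. For~$T\geq1$, let~$\phi_T$ be the stationary, square integrable solution of
\[
T^{-1}\phi_T+\mathcal L(\ell_1+\phi_T)=0.
\]
It attains the minimum in
\[
\ahom_T:=\min_{\phi\ \mathrm{stationary}}\E\bigg[\sum_{i=1}^d\a(\{0,e_i\})\big|\nabla(\ell_1+\phi)(\{0,e_i\})\big|^2+T^{-1}\phi(0)^2\bigg]\leq1.
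\]
For every law~$\m$, every~$R$ and every~$T\geq1$, we have
\begin{equation}\label{e.massive}
\ahom_T\leq\sigma_R+R^2/T\qquad\mbox{and}\qquad\sigma_R\leq\ahom_T+CT^{1/2}/R.
\end{equation}
For the first bound, tile~$\Zd$ by translates of~$\cu_R$, glue the functions~$u-\ell_1$, which are bounded by~$R$, and average over the~$R^d$ shifts of the tiling. The result is stationary, and the bound follows by convexity. For the second, test~\eqref{e.defnu} with~$\ell_1+\chi\phi_T$, where~$\chi$ is a cutoff with a transition layer of width~$T^{1/2}$, and use~$\E[\phi_T(0)^2]\leq T$. It follows from~\eqref{e.massive} that~$\ahom_T$ decreases to~$\ahom$ as~$T\to\infty$.

\begin{lemma}\label{l.elliptic}
If~$\m$ is supported in~$[\delta,1]$, with~$\delta>0$, then
\[
\sigma_R-\ahom\leq C\delta^{-1}R^{-1/6}.
\]
\end{lemma}
\begin{proof}
Let~$T\geq2$ and let~$G$ be the Green function of~$T^{-1}+\mathcal L$.

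\smallskip

\noindent\emph{Step 1.} We show that~$|\phi_T|\leq CT^{1/2}\log T$. The function~$T^{-1}G(x,\cdot)$ is a probability mass function. Test the equation for~$G(x,\cdot)$ with~$\psi^2G(x,\cdot)$, where~$\psi$ is a truncation of~$\exp(c|\cdot-x|/T^{1/2})$. Since~$\a\leq1$, for small~$c$ we get~$\sum\psi^2G(x,\cdot)^2\leq2TG(x,x)\leq2T^2$. Hence
\[
T^{-1}G(x,y)\leq2\exp\big(-c|y-x|/T^{1/2}\big).
\]
The claim now follows from~$\phi_T(x)=\sum_yT^{-1}G(x,y)(y_1-x_1)$.

\smallskip

\noindent\emph{Step 2.} We estimate~$\E[\phi_T(0)^2]$. Let~$F$ be the average of~$\phi_T$ over~$B_r$, and let~$g$ be the average of~$G(x,\cdot)$ over~$x\in B_r$. Then~$\E[F]=0$, and the energy estimate gives~$\delta\sum|\nabla g|^2\leq Tr^{-d}$. If one conductance~$\a(e)$ is resampled, and primes denote the new quantities, then
\[
F-F'=-(\a(e)-\a'(e))\,\nabla g(e)\,\nabla(\ell_1+\phi_T')(e).
\]
By the Efron--Stein inequality and Step~1, $\var[F]\leq C\delta^{-1}r^{-d}T^2\log^2T$. On the other hand, $\E[|\nabla\phi_T(e)|^2]\leq C\delta^{-1}$ for each edge, and therefore $\E[|\phi_T(0)-F|^2]\leq C\delta^{-1}r^2$. Taking~$r=\lceil T^{2/5}\rceil$ and using~$d\geq3$, we obtain $\E[\phi_T(0)^2]\leq C\delta^{-1}T^{5/6}$.

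\smallskip

\noindent\emph{Step 3.} Testing the definition of~$\ahom_T$ with~$\phi_{2T}$ gives
\[
\ahom_T-\ahom_{2T}\leq(2T)^{-1}\E[\phi_{2T}(0)^2]\leq C\delta^{-1}T^{-1/6}.
\]
Summing over dyadic multiples of~$T$ yields~$\ahom_T-\ahom\leq C\delta^{-1}T^{-1/6}$. We conclude by~\eqref{e.massive} with~$T=2R$.
\end{proof}

\section{The finite-size criterion}\label{s.criterion}

In this section we prove Theorem~\ref{t.criterion}. We work in the Bernoulli case, and we repeatedly use the FKG inequality: increasing events are positively correlated~\cite[Theorem~2.4]{G}.

\subsection{Rough sketch of the argument}
The current of the cell problem is a superposition of open paths. If the energy is not small, many of these paths cross a wedge of opening~$\pi/4$. Four independent mirror images of such a family fit together into a family of \emph{U-turns}, which leave the hyperplane~$H_0$, travel through~$\{x_1>0\}$ and come back far from where they started. We use the U-turns in two ways.

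First, a layer of U-turns placed on top of a half-space merges the clusters which it links. Clusters cannot keep merging layer after layer, so most of the pairs of points linked by U-turns must have a fair chance of being connected already. This forces some clusters in a half-space to be almost dense on the boundary. We call the points of such clusters \emph{seeds}.

Second, the family of U-turns of size~$n$ has total weight about~$n^{d-1}$ and energy at most~$4n^d$. By Talagrand's inequality, two sets joined by a fair share of its expected weight fail to be connected with probability about~$\exp(-n^{d-2})$. This is where we need~$d\geq3$. It shows that, with overwhelming probability, each seed is connected to a new one in any prescribed lateral direction. We can then follow any route in~$H_0$, and local uniqueness is a consequence.

\subsection{Conventions on scales}
We argue by contradiction. If Theorem~\ref{t.criterion} is false, there is a sequence of pairs~$(L,p)$, with~$L\to\infty$, along which
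\begin{equation}\label{e.hyp}
\sigma_L(p)\geq L^{-o(1)}
\end{equation}
and~\eqref{e.criterion} fails. We fix a sequence satisfying~\eqref{e.hyp} and prove that~\eqref{e.criterion} holds for all of its sufficiently late terms.

We write~$X\gtrapprox Y$ if~$X\geq L^{-o(1)}Y$ along the sequence, uniformly in any other variables. All statements in this section are understood for large~$L$. A \emph{mesoscale} is an integer~$n=n(L)$ such that~$\log n/\log L$ has a limit in~$(0,1)$. By~\eqref{e.subadd}, every mesoscale satisfies
\begin{equation}\label{e.meso}
\sigma_n\geq\sigma_L-dn/L\gtrapprox1.
\end{equation}

\subsection{Current lines}
A \emph{weighted family} is a random nonnegative function~$U$ on a finite set of paths, none of which repeats an edge, such that~$U(\gamma)=0$ unless~$\gamma$ is open. The \emph{load} of an edge~$e$ is~$\sum_{\gamma\ni e}U(\gamma)$, and the \emph{energy} of~$U$ is the sum of the squares of the loads. We write~$U(x,y)$ for the total weight of the paths from~$x$ to~$y$.

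Let~$\pi(t,n)$ be the probability that the origin is joined to~$H_t$ by an open path lying in~$B_n\cap\{0<x_1<t\}$. Let~$\bar y$ be the image of~$y$ under the reflection~$x_2\mapsto-x_2$, and set
\[
\Sigma_n:=\{y\in H_0\cap B_{2n}\,:\,y_2>0\}.
\]

\begin{lemma}[Arms and U-turns]\label{l.lines}
Let~$n$ be a mesoscale.

\emph{(a)} There exists~$n'\gtrapprox n$ such that~$\pi(t,n)\gtrapprox1$ for~$1\leq t\leq n'$.

\emph{(b)} There exists a weighted family~$U$ of paths which lie in $B_{2n}\cap\{x_1>0\}$ and go from~$\Sigma_n$ to its mirror image. It depends only on the edges in $B_{2n}\cap\{x_1>0\}$, its energy is at most~$4n^d$, and
\begin{equation}\label{e.rows}
\sum_{y'\in\Sigma_n}U(y,\bar y')\leq1\qquad\mbox{for every }y\in\Sigma_n.
\end{equation}
Moreover, there is a symmetric matrix~$A$ indexed by~$\Sigma_n$, with nonnegative entries, such that
\begin{equation}\label{e.square}
M(y,y'):=\E[U(y,\bar y')]=\sum_{z}A(z,y)A(z,y'),
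\end{equation}
and the row sums~$\rho(y):=\sum_zA(y,z)$ satisfy
\begin{equation}\label{e.rho}
\rho\leq1\qquad\mbox{and}\qquad\sum_y\rho(y)\gtrapprox n^{d-1}.
\end{equation}
\end{lemma}
\begin{proof}
Write~$\eta:=\sigma_n\gtrapprox1$.

\smallskip

\noindent\emph{Step 1.} We decompose the current into paths. Let~$u$ be a minimizer for~$\nu(\cu_n)$. Send the current~$j(e):=\a(e)|\nabla u(e)|$ along each~$e\in E_n$ in the direction in which~$u$ increases. This flow has no cycles and is conserved in~$\cu_n^\circ$. Hence
\[
j(e)=\sum_{\gamma\ni e}w_\gamma,\qquad w_\gamma>0,
\]
where the~$\gamma$ are open paths in~$\cu_n$, with both endpoints in~$\cu_n\setminus\cu_n^\circ$, along which~$u$ is strictly increasing. Let~$\Delta_\gamma$ be the increase of~$u$ along~$\gamma$. It is also the increase of~$x_1$, so it is an integer between~$1$ and~$\min(n,|\gamma|)$, where~$|\gamma|$ is the number of edges. We have
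\begin{equation}\label{e.paths}
\sum_\gamma w_\gamma\Delta_\gamma=\sum_ej(e)^2=n^d\nu(\cu_n)\leq n^d,\qquad\sum_\gamma w_\gamma|\gamma|=\sum_ej(e)\leq Cn^d.
\end{equation}
The weight~$J(x):=\sum_{\gamma\ni x}w_\gamma$ through a vertex is at most~$\sum_{e\ni x}j(e)$, so
\begin{equation}\label{e.J}
\sum_xJ(x)^2\leq4dn^d.
\end{equation}

Let~$b:=c\eta^2$, and call~$\gamma$ \emph{long} if~$\Delta_\gamma\geq b^2n$. The paths with~$|\gamma|\leq bn$ stay in a boundary layer of at most~$Cbn^d$ edges. By the Cauchy--Schwarz inequality, they contribute at most~$Cb^{1/2}n^d$ to~$\sum w_\gamma\Delta_\gamma$. The other paths which are not long have~$\Delta_\gamma\leq b|\gamma|$ and contribute at most~$Cbn^d$. For small~$c$ we conclude that
\begin{equation}\label{e.long}
\E\bigg[\sum_{\gamma\ \mathrm{long}}w_\gamma\Delta_\gamma\bigg]\geq\tfrac12\eta n^d.
\end{equation}

\smallskip

\noindent\emph{Step 2.} We prove~(a). Let~$\gamma$ be a long path which starts on~$H_{a_0}$. For each integer~$a\in[a_0,a_0+\frac12\Delta_\gamma]$, let~$x^a$ be the last vertex of~$\gamma$ on~$H_a$. There are between~$\frac12\Delta_\gamma$ and~$n$ such vertices. After~$x^a$, the path lies in~$\{x_1>a\}$ and rises by at least~$\frac12\Delta_\gamma$. Thus, for~$t\leq n':=\frac12b^2n$, the event defining~$\pi(t,n)$, translated to~$x^a$, occurs. By~\eqref{e.long}, \eqref{e.J} and the Cauchy--Schwarz inequality,
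\[
\tfrac14\eta n^d\leq(4dn^d)^{1/2}\big((n+1)^d\pi(t,n)\big)^{1/2}.
\]

\smallskip

\noindent\emph{Step 3.} We construct a family of crossings of a wedge. For each~$\gamma$ and~$a$ as in Step~2, choose~$\varsigma\in\{-1,1\}$ so that~$g(x):=x_1-\varsigma x_2$ increases by at least~$\frac12\Delta_\gamma$ from~$x^a$ to the end of~$\gamma$. For each integer~$a'$ with $0<a'-g(x^a)\leq\lceil\frac12\Delta_\gamma\rceil$, consider the piece of~$\gamma$ from~$x^a$ to the first subsequent vertex at which~$g=a'$. This piece lies in the wedge~$\{x_1>a,\ g<a'\}$ and joins its two faces. We give it the weight~$w_\gamma$ and the label~$(a,a',\varsigma)$.

The path~$\gamma$ produces at least~$\frac14\Delta_\gamma^2$ pieces, with distinct labels, and each of its vertices is an endpoint of at most~$2n$ of them. By~\eqref{e.long}, the expected total weight of the pieces is at least~$\frac18b^2\eta n^{d+1}$. Discard those which have an endpoint with~$J>D$. By~\eqref{e.J}, their total weight is at most~$8dn^{d+1}/D$. With~$D:=C\eta^{-5}$, the expected weight of the remaining pieces is at least~$c\eta^5n^{d+1}$. There are at most~$Cn^2$ labels, so some deterministic label carries an expected weight of at least~$c\eta^5n^{d-1}$.

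Keep only the pieces with this label and divide their weights by~$D$. The lattice symmetry~$x\mapsto(x_1-a,\varsigma x_2+a'-a,x_3,\dots,x_d)$ maps them into
\[
V:=B_{2n}\cap\{0<x_1<x_2\}.
\]
Finally, replace the weights by their conditional expectations given the edges in~$V$. We obtain a weighted family~$W$, depending only on the edges in~$V$, of paths from~$\Sigma_n$ to~$\{x_1=x_2>0\}$ which lie in~$V$. The total weight of the paths with any given endpoint is at most one. The energy is at most~$n^d$, by~\eqref{e.paths} and Jensen's inequality. The matrix~$K(y,z):=\E[W(y,z)]$ has row and column sums at most one, and the sum of its entries is at least~$c\eta^{10}n^{d-1}$.

\smallskip

\noindent\emph{Step 4.} We prove~(b). Reflect~$V$ in~$\{x_1=x_2\}$, and then reflect the two wedges in~$\{x_2=0\}$. We get four consecutive wedges in~$\{x_1>0\}$ with disjoint sets of edges. Each carries a reflected copy of~$W$, constructed from its own edges, and these copies are independent. Reverse the direction of the paths in the second and fourth wedges. Let~$U$ assign to each concatenation of four paths the product of their weights.

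The bound on the weight at each endpoint gives~\eqref{e.rows}. It also shows that the load of an edge under~$U$ is at most its load under the corresponding copy of~$W$. By independence, \eqref{e.square} holds with~$A:=KK^t$. Clearly~$\rho\leq1$. Since~$z$ ranges over at most~$Cn^{d-1}$ points,
\[
\sum_y\rho(y)=\sum_z\Big(\sum_yK(y,z)\Big)^2\geq c\eta^{20}n^{d-1}.\qedhere
\]
\end{proof}

\subsection{Clusters which are dense on a hyperplane}
For~$x\in H_0$, let~$S_r(x)$ be the set of points of~$H_0$ which are connected to~$x$ by an open path in~$B_r(x)\cap\{x_1\leq0\}$. For the rest of the section we set
\[
h:=\lfloor L^{1/4}\rfloor.
\]

\begin{lemma}\label{l.dense}
We have~$\E[|S_h(0)|]\gtrapprox h^{d-1}$.
\end{lemma}
\begin{proof}
Fix~$\ep\in(0,\frac1{20})$, and put~$\lambda:=\lfloor L^\ep\rfloor$ and~$n:=\lfloor h/\lambda^4\rfloor$. Since~$\ep$ is arbitrary, it suffices to show that every subsequence has a further subsequence along which~$\E[|S_h(0)|]\gtrapprox n^{d-1}$. Let~$U$, $A$ and~$M$ be given by Lemma~\ref{l.lines} at the scale~$n$.

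\smallskip

\noindent\emph{Step 1.} We select a cluster size. For~$0\leq i\leq\lceil d/\ep\rceil$, set
\[
r_i:=10^in\lambda^3\qquad\mbox{and}\qquad q_i:=\P[\,|S_{r_i}(0)|\geq\lambda^i\,].
\]
The first of the~$q_i$ equals one and the last equals zero. Pass to a subsequence along which each~$\log q_i/\log L$ converges in~$[-\infty,0]$. There are then a fixed index~$i$ and a fixed~$\ep'>0$ such that
\begin{equation}\label{e.gap}
q_i\gtrapprox1\qquad\mbox{and}\qquad q_{i+1}\leq L^{-\ep'}.
\end{equation}
Write~$r:=r_i$, $N:=\lambda^i$ and, for~$z\in H_0$, $\tau(z):=\P[z\in S_{10r}(0)]$.

\smallskip

\noindent\emph{Step 2.} We find a layer in which few clusters merge. For~$0\leq t\leq2n\lambda^2$, let
\[
Q_t:=[-r,t]\times[-4r,4r]^{d-1}.
\]
Call~$z\in H_0\cap B_{3r}$ \emph{rich} if~$|S_r(z)|\geq N$. Call a cluster of the open edges in~$Q_t$ rich if it contains a rich point, and let~$Z_t$ be the number of rich clusters. Then~$Z_t$ is nonincreasing in~$t$, and~$Z_0\leq Cr^{d-1}/N$. Hence there is a deterministic~$t\in\{0,2n,\dots,2n(\lambda^2-1)\}$ such that
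\begin{equation}\label{e.fewmergers}
\E[Z_t-Z_{t+2n}]\leq\frac{Cr^{d-1}}{N\lambda^2}.
\end{equation}

Let~$y,y'\in H_t\cap B_{2r}$. The event that~$y$ belongs to a rich cluster of~$Q_t$ is increasing. Its probability is at least~$\pi(t,r_0)q_i$, where~$\pi(0,r_0):=1$. Indeed, we may first join~$y$ to a point of~$H_0$ using only edges in~$\{0<x_1<t\}$, and the richness of that point is independent of these edges. By Lemma~\ref{l.lines}(a) and~\eqref{e.gap},
\[
\vartheta:=(\pi(t,r_0)q_i)^2-q_{i+1}\gtrapprox1.
\]
Let~$D(y,y')$ be the event that~$y$ and~$y'$ belong to distinct rich clusters of~$Q_t$, and that the cluster of~$y$ has fewer than~$\lambda N$ points on~$H_t$. Since $Q_t\subseteq B_{10r}(y)\cap\{x_1\leq t\}$, the FKG inequality gives
\begin{equation}\label{e.D}
\P[D(y,y')]\geq\vartheta-\tau(y'-y).
\end{equation}

\smallskip

\noindent\emph{Step 3.} We show that most U-turns join points which are often connected below the hyperplane. Translate the construction of~$U$ by each of the vectors~$te_1+v$, with~$v\in(4n+1)\Zd\cap H_0\cap B_r$, and let~$\widetilde U$ be the sum of the resulting families. There are at least~$c(r/n)^{d-1}$ translates, and they lie in disjoint boxes. The paths of~$\widetilde U$ lie in~$Q_{t+2n}$, their endpoints belong to~$H_t\cap B_{2r}$, and~$\widetilde U$ is independent of the edges in~$Q_t$.

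If~$\widetilde U(y,y')>0$ and~$D(y,y')$ occurs, then the cluster of~$y$ in~$Q_t$ merges with another rich cluster in~$Q_{t+2n}$. At most~$2(Z_t-Z_{t+2n})$ rich clusters do so. By~\eqref{e.rows},
\[
\sum_{y,y'}\widetilde U(y,y')\indc_{D(y,y')}\leq2\lambda N(Z_t-Z_{t+2n}).
\]
Taking expectations and using~\eqref{e.fewmergers} and~\eqref{e.D}, we obtain
\[
\sum_{y,y'\in\Sigma_n}M(y,y')\big(\vartheta-\tau(\bar y'-y)\big)_+\leq C\lambda^{-1}n^{d-1}.
\]
Call~$z\in H_0$ \emph{good} if~$\tau(z)\geq\vartheta/2$, and call a pair~$(y,y')$ good if~$\bar y'-y$ is good. We have shown that
\begin{equation}\label{e.badpairs}
\sum_{(y,y')\ \mathrm{not\ good}}M(y,y')\leq L^{-\ep/2}n^{d-1}.
\end{equation}

\smallskip

\noindent\emph{Step 4.} We produce many displacements along a coordinate axis. Give the triple~$(y,y',y'')\in\Sigma_n^3$ the weight
\[
\sum_zA(z,y)A(z,y')A(z,y'').
\]
By~\eqref{e.rho} and H\"older's inequality, the total weight is~$\sum_z\rho(z)^3\gtrapprox n^{d-1}$. The marginal of any two of the variables is bounded by~$M$, and the marginal of any one of them is bounded by one. By~\eqref{e.badpairs}, the triples for which $(y,y')$, $(y'',y')$ and~$(y'',y)$ are all good have total weight~$\gtrapprox n^{d-1}$. Hence~$\gtrapprox n^{d-1}$ points~$y$ occur in such a triple. For these,
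\[
-2y_2e_2=\bar y-y=(\bar y'-y)-(\bar y'-y'')+(\bar y-y'').
\]
The set of good vectors is invariant under permutations and sign changes of the lateral coordinates. Thus there is a set~$\mathcal R$ of~$\gtrapprox n$ integers such that~$2ke_m$ is a sum of three good vectors whenever~$k\in\mathcal R$ and~$2\leq m\leq d$.

Each of the~$|\mathcal R|^{d-1}$ points~$\sum_{m=2}^d2k_me_m$, with~$k_m\in\mathcal R$, is therefore a sum of~$3(d-1)$ good vectors. By the FKG inequality and~$30dr\leq h$, it belongs to~$S_h(0)$ with probability at least~$(\vartheta/2)^{3(d-1)}\gtrapprox1$. This proves the lemma.
\end{proof}

\subsection{Propagation of seeds}
Since~$|S_h(0)|\leq(3h)^{d-1}$, Lemma~\ref{l.dense} provides a number~$\zeta\gtrapprox1$ such that
\[
\P\big[\,|S_h(0)|\geq\zeta h^{d-1}\,\big]\geq\zeta.
\]
We call~$x\in H_0$ a \emph{seed} if~$|S_h(x)|\geq\zeta h^{d-1}$. We now reset the parameters to
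\[
\lambda:=\lfloor L^{1/(32d)}\rfloor,\qquad n:=\lambda h,\qquad m:=\lfloor L^{1/3}\rfloor,
\]
so that~$n/m\to0$.

\begin{lemma}\label{l.seeds}
Let~$x\in H_0$ and~$e\in\{\pm e_2,\dots,\pm e_d\}$. Outside an event of probability at most~$\exp(-\lambda^{1/2})$, the following holds. If~$x$ is a seed, then it is connected by an open path in~$B_{5n}(x)$ to a seed~$x'$ such that
\begin{equation}\label{e.step}
|x'-x-se|\leq3h\qquad\mbox{for some }s\in[6dh,4n].
\end{equation}
\end{lemma}
\begin{proof}
By symmetry we may take~$x=0$ and~$e=-e_2$. Let~$U$, $A$, $M$ and~$\rho$ be given by Lemma~\ref{l.lines} at the scale~$n$.

\smallskip

\noindent\emph{Step 1.} We find U-turns of many different widths. Partition~$H_0$ into cubes of~$h^{d-1}$ points, and consider their nonempty intersections~$I$ with~$\Sigma_n$. There are at most~$C\lambda^{d-1}$ of them. By~\eqref{e.rho}, $\gtrapprox\lambda^{d-1}$ of them satisfy $\sum_{y\in I}\rho(y)\gtrapprox h^{d-1}$. For these, \eqref{e.square} and the Cauchy--Schwarz inequality give
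\begin{equation}\label{e.MI}
M_I:=\sum_{y,y'\in I}M(y,y')=\sum_z\Big(\sum_{y\in I}A(z,y)\Big)^2\gtrapprox\lambda^{-2(d-1)}n^{d-1}.
\end{equation}
At most~$C\lambda^{d-2}$ cubes share the same range of~$x_2$. We can therefore choose $k\gtrapprox\lambda$ sets~$I_1,\dots,I_k$ satisfying~\eqref{e.MI}, and a point in each, whose second coordinates~$t_1,\dots,t_k$ belong to~$[3dh,2n]$ and differ from one another by at least~$5h$. Put~$z_i:=-2t_ie_2$. If~$y,y'\in I_i$, then~$|\bar y'-y-z_i|\leq2h$. The boxes~$B_{4h}(z_i)$ are disjoint from each other and from~$B_h$.

\smallskip

\noindent\emph{Step 2.} We find a target. Condition on the edges in~$B_h\cap\{x_1\leq0\}$, and suppose that~$S:=S_h(0)$ has at least~$\zeta h^{d-1}$ points. Let~$T_i$ be the set of seeds in~$B_{3h}(z_i)$. The sets~$T_i$ are independent of each other and of the conditioning. For~$v\in H_0$, define
\[
Y_i(v):=\sum_{y,y'\in I_i}M(y,y')\,\indc_{\{y+v\in S\}}\indc_{\{\bar y'+v\in T_i\}}.
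\]
If~$y,y'\in I_i$ and~$y+v\in S$, then~$\bar y'+v\in B_{3h}(z_i)$, so this point belongs to~$T_i$ with probability at least~$\zeta$. Thus~$\sum_vY_i(v)$ lies between~$0$ and~$|S|M_{I_i}$, and its expectation is at least~$\zeta|S|M_{I_i}$. It is therefore at least~$\frac12\zeta|S|M_{I_i}$ with probability at least~$\frac12\zeta$. At most~$(3h)^{d-1}$ vectors~$v$ contribute to the sum. Hence, outside an event of probability~$(1-\frac12\zeta)^k\leq\exp(-\lambda^{2/3})$, there exist~$i$ and~$v\in H_0\cap B_{2n+h}$ such that
\begin{equation}\label{e.target}
Y_i(v)\geq c\zeta^2M_{I_i}\geq\lambda^{-2d}n^{d-1}.
\end{equation}

\smallskip

\noindent\emph{Step 3.} We connect~$S$ to the target. Condition on all of the edges in $\{x_1\leq0\}$, and fix~$i$ and~$v$ satisfying~\eqref{e.target}. Consider the translate of~$U$ by~$v$, which depends only on the edges in~$B_{2n}(v)\cap\{x_1>0\}$. Let~$F$ be the total weight of its paths from~$S$ to~$T_i$. We have~$F\leq Cn^{d-1}$ by~\eqref{e.rows}, and~$\E[F]\geq\lambda^{-2d}n^{d-1}$ by~\eqref{e.target}. Therefore
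\[
\P\big[F\geq\tfrac12\lambda^{-2d}n^{d-1}\big]\geq c\lambda^{-2d}.
\]
Let~$\mathcal N$ be the event that no open path in~$B_{2n}(v)\cap\{x_1>0\}$ joins~$S$ to~$T_i$. If~$\omega'\in\mathcal N$, then each path counted in~$F(\omega)$ has an edge on which~$\omega$ and~$\omega'$ differ. The loads of the edges on which they differ thus add up to at least~$F(\omega)$. Since the energy is at most~$4n^d$, we get~$d_{\mathcal N}\geq F/(2n^{d/2})$. Now~\eqref{e.talagrand} and~$d\geq3$ give
\[
\P[\mathcal N]\leq C\lambda^{2d}\exp\big(-\tfrac1{64}\lambda^{-4d}n^{d-2}\big)\leq\exp(-L^{1/9}).
\]
Outside~$\mathcal N$, the origin is connected in~$B_{5n}$ to a point of~$T_i$. That point satisfies~\eqref{e.step} with~$s=2t_i$.
\end{proof}

Recall that~$\ell=L^{7d^2}$.

\begin{lemma}\label{l.follow}
Let~$\Gamma$ be a deterministic lattice path in~$H_0$ with at most~$\ell^2$ edges. With probability at least~$1-\exp(-L^{1/(80d)})$, there is an open path which stays within distance~$m$ of~$\Gamma$, and whose two endpoints are within distance~$m$ of the respective endpoints of~$\Gamma$.
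\end{lemma}
\begin{proof}
There is a seed within distance~$n$ of the first vertex of~$\Gamma$ except with probability~$\exp(-\lambda^{1/2})$, since at least~$c\lambda^{d-1}$ points there have independent chances~$\zeta$ of being seeds. By a union bound, with the stated probability there is such a seed and the conclusion of Lemma~\ref{l.seeds} holds for every~$e$ and every~$x\in H_0$ within distance~$m$ of~$\Gamma$. We work on this event.

Let~$y$ be a vertex of~$\Gamma$, and let~$x$ be a seed with~$16dn<D\leq m$, where~$D:=|y-x|_2$. Choose a lateral direction~$e$ with~$e\cdot(y-x)\geq D/\sqrt d$, and let~$x'$ be as in~\eqref{e.step}. Since~$|x'-x-se|_2\leq s/(2\sqrt d)$, we have
\[
|y-x'|_2^2\leq D^2-sD/\sqrt d+4s^2<D^2.
\]
After finitely many such moves we reach a seed within Euclidean distance~$16dn$ of~$y$. Start from the initial seed, and apply this procedure to each vertex of~$\Gamma$ in turn. All of the connections used are within distance~$Cn\leq m$ of~$\Gamma$.
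\end{proof}

\subsection{From slabs to local uniqueness}

\begin{lemma}\label{l.slab}
Any two points~$x,y\in H_0\cap B_{6\ell}$ are joined by an open path lying in~$B_{7\ell}\cap\{0<x_1<L\}$ with probability at least~$L^{-6d^2}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l.lines}(a), for~$1\leq k\leq m$ the origin is connected to the boundary of~$B_k$ with probability~$\gtrapprox1$. By symmetry, for each~$i$ there is a point~$z$ with~$z_i=k$ which is connected to the origin in~$B_k$ with probability at least~$L^{-d}$. Reflecting in~$\{x_i=k\}$ and using the FKG inequality, we see that the origin is connected to~$2ke_i$ in~$B_k\cup B_k(2ke_i)$ with probability at least~$L^{-2d}$. Also~$p\geq\sigma_L\geq1/L$. Moving along one axis at a time, we find that each point of~$B_m$ is connected to the origin in~$B_{2m}$ with probability at least~$L^{-d(2d+1)}$.

Let~$\Gamma$ be a shortest lattice path from~$x$ to~$y$. By Lemma~\ref{l.follow}, there are deterministic points~$x'\in B_m(x)$ and~$y'\in B_m(y)$ which are connected within distance~$m$ of~$\Gamma$ with probability at least~$L^{-d}$. Hence~$x$ and~$y$ are connected within distance~$2m$ of~$\Gamma$ with probability at least~$L^{-d-2d(2d+1)}$.

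Finally, let~$t:=\lfloor L^{1/2}\rfloor$. By Lemma~\ref{l.lines}(a), some deterministic~$v\in H_t$ is joined to the origin in~$B_{\lfloor L^{3/4}\rfloor}\cap\{0<x_1<t\}$ with probability at least~$L^{-d}$. Join~$x$ to~$x+v$, then~$x+v$ to~$y+v$, and then~$y+v$ to~$y$. These three connections lie in the required set. By the FKG inequality they all occur with probability at least~$L^{-4d^2-5d}\geq L^{-6d^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.criterion}]
\emph{Step 1.} We show that crossings of the same slab are connected. Fix a direction, say the first, and an integer~$a$ with $[a,a+\ell]\subseteq[-4\ell,4\ell]$. Fix~$x,y\in H_a\cap B_{6\ell}$. For~$0\leq k\leq\ell/L$, let~$\mathcal A_k$ be the event that each of~$x$ and~$y$ is connected to~$H_{a+kL}$ in $B_{6\ell}\cap\{a\leq x_1\leq a+kL\}$, but they are not connected to each other in~$B_{7\ell}\cap\{x_1\leq a+kL\}$. These events decrease with~$k$, and~$\mathcal A_k$ depends only on the edges in~$\{x_1\leq a+kL\}$. On~$\mathcal A_k$, apply Lemma~\ref{l.slab} in the next slab to two points of~$H_{a+kL}$ reached from~$x$ and~$y$. This gives
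\[
\P[\mathcal A_{k+1}]\leq(1-L^{-6d^2})\P[\mathcal A_k],\qquad\mbox{and so}\qquad\P[\mathcal A_{\ell/L}]\leq e^{-L}.
\]
Outside an event of probability~$C\ell^{2d}e^{-L}$, it follows that, for all~$i$ and~$a$, any two open paths in~$B_{6\ell}$ which cross~$\{a\leq x_i\leq a+\ell\}$ are connected in~$B_{7\ell}$.

\smallskip

\noindent\emph{Step 2.} We conclude. Property~(U1) follows from Lemma~\ref{l.follow}, applied to the segment from~$-\lfloor3\ell/4\rfloor e_2$ to~$\lfloor3\ell/4\rfloor e_2$. Next, for each pair~$i\neq j$, apply Lemma~\ref{l.follow} to a shortest path from~$-5\ell(e_i+e_j)$ to~$5\ell(e_i+e_j)$. This path lies in a coordinate hyperplane, since~$d\geq3$. We obtain an open path~$\gamma_{ij}$ in~$B_{6\ell}$ which crosses all of the slabs of Step~1 in both directions~$i$ and~$j$. Any open path in~$B_{4\ell}$ of diameter at least~$\ell$ crosses one of the slabs of Step~1. Any two such paths are therefore connected in~$B_{7\ell}$ to a common~$\gamma_{ij}$, which gives~(U2). The total probability of failure is at most
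\[
C\exp(-L^{1/(80d)})+C\ell^{2d}e^{-L}\leq\exp(-L^{1/(100d)}).
\]
Thus~\eqref{e.criterion} holds for all sufficiently late terms of our sequence, which is the desired contradiction.
\end{proof}

\section{Removal of the ellipticity}\label{s.remove}

We return to a general law~$\m$. Our aim is to compare~$\a$ with the uniformly elliptic field~$\a\vee\delta$, to which Lemma~\ref{l.elliptic} applies. For this we need to bound the gradient of a solution without the weight~$\a$. Given an integer~$L$, set
\[
\ell:=L^{7d^2},\qquad s:=\ell^{2d+3},\qquad N:=s^{2d+1}.
\]

\begin{proposition}\label{p.floor}
Let~$\kappa$ be as in Theorem~\ref{t.criterion}. There exists~$L_1(d)<\infty$ such that, if~$L\geq L_1$ and~$\sigma_L(\a)\geq2L^{-\kappa}$, then, for all~$R\in[N,N^{50}]$ and~$\delta\in(0,1]$,
\[
\sigma_R(\a\vee\delta)\leq\sigma_R(\a)+\delta N+CR^{-1}.
\]
\end{proposition}
\begin{proof}
Let~$\bb:=\a\vee R^{-3}$, and let~$u$ be the minimizer in~\eqref{e.defnu} for~$\bb$. We will find an event~$\mathcal G$, with~$\P[\mathcal G]\geq1-R^{-1}$, on which
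\begin{equation}\label{e.unweighted}
\sum_{e\in E_R}|\nabla u(e)|^2\leq NR^d.
\end{equation}
This suffices. Indeed, testing with~$u$ gives $\sigma_R(\a\vee\delta)\leq\sigma_R(\bb)+\delta N+R^{-1}$, and~\eqref{e.lip} gives~$\sigma_R(\bb)\leq\sigma_R(\a)+dR^{-1}$.

\smallskip

\noindent\emph{Step 1.} We define~$\mathcal G$. Call an edge \emph{$\tau$-open} if~$\bb(e)\geq\tau$. Put~$\tau_0:=L^{-4}$ and~$p_0:=\P[\a(e)\geq\tau_0]$. By monotonicity and~\eqref{e.lip},
\[
\sigma_L(p_0)\geq\sigma_L(\a)-dL^2\tau_0\geq L^{-\kappa}.
\]
For every~$\tau\leq\tau_0$, the~$\tau$-open edges form a Bernoulli percolation with parameter at least~$p_0$, so Theorem~\ref{t.criterion} applies to them. Let~$\mathcal G$ be the event that~$\U_\ell(x)$ holds for the~$\tau$-open edges, for every~$x\in B_{3R}$ and every level~$\tau=2^{-k}\tau_0\geq\frac12R^{-3}$ with~$k\geq0$. Since~$R$ is at most a fixed power of~$L$, a union bound gives~$\P[\mathcal G]\geq1-R^{-1}$. From now on we work on~$\mathcal G$.

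Let~$\mathcal C$ be the set of vertices which belong to a~$\tau_0$-open path of diameter exactly~$\ell$, and let~$\mathcal C':=\mathcal C\cup(\Zd\setminus\cu_R^\circ)$. Fix~$x\in\cu_R$ and set
\[
\mathcal E(x):=\sum_{e\ \mathrm{in}\ B_{2s}(x)}\bb(e)|\nabla u(e)|^2.
\]

\smallskip

\noindent\emph{Step 2.} We show that
\begin{equation}\label{e.osc}
\osc_{\mathcal C'\cap B_s(x)}u\leq C\ell+C\big(s^d\tau_0^{-1}\mathcal E(x)\big)^{1/2}.
\end{equation}
Chain the events~$\U_\ell(z)$ at the level~$\tau_0$ along a lattice path. This shows that any two points of~$\mathcal C\cap B_{s+2\ell}(x)$ are joined by a~$\tau_0$-open path in~$B_{2s}(x)$, so the oscillation of~$u$ on this set is bounded by the second term in~\eqref{e.osc}. If~$y\in B_s(x)\setminus\cu_R^\circ$, then some box~$B_\ell(z)$ with~$|z-y|\leq\ell$ is disjoint from~$\cu_R^\circ$. By~(U1) it contains a point~$y'\in\mathcal C$, and~$|u(y)-u(y')|\leq2\ell$ because~$u=\ell_1$ at both points. This proves~\eqref{e.osc}.

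\smallskip

\noindent\emph{Step 3.} We show that every long path contains an edge which is well attached to~$\mathcal C$. Call an edge~$e$ \emph{anchored} if each endpoint~$y$ of~$e$ is joined to~$\mathcal C$ by a path in~$B_{7\ell}(y)$ whose edges satisfy~$\bb\geq\frac12\tau_0\bb(e)$. We claim that every lattice path~$\gamma$ in~$B_{2s}(x)$ of diameter~$\ell$ contains an anchored edge.

Let~$e$ be an edge of~$\gamma$ with the smallest value of~$\bb$, and let~$y$ be an endpoint of~$e$. Let~$\tau$ be the largest of the levels~$2^{-k}\tau_0$ which does not exceed~$\bb(e)$. Then~$\tau\geq\frac12\tau_0\bb(e)$ and~$\tau\geq\frac12R^{-3}$. The path~$\gamma$ is~$\tau$-open and lies in~$B_\ell(y)$. By~(U1) at the level~$\tau_0$, the box~$B_\ell(y)$ also contains a~$\tau_0$-open path of diameter~$\ell$, whose vertices are in~$\mathcal C$. By~(U2) at the level~$\tau$, the two paths are connected by~$\tau$-open edges in~$B_{7\ell}(y)$. Hence~$e$ is anchored.

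\smallskip

\noindent\emph{Step 4.} We prove an approximate maximum principle:
\begin{equation}\label{e.maxprinciple}
\max_{B_1(x)}u\leq1+\max_{\mathcal C'\cap B_s(x)}u.
\end{equation}
Let~$f:=(u-\max_{\mathcal C'\cap B_s(x)}u)_+$ and, for~$r\leq s$,
\[
\Phi(r):=\sum_{e\ \mathrm{in}\ B_r(x)}\bb(e)|\nabla f(e)|^2.
\]
Suppose that~$r+16\ell\leq s$. Let~$V$ be the set of vertices which can be reached from~$B_{r+8\ell}(x)$ without using an anchored edge. By Step~3, $V\subseteq B_{r+9\ell-1}(x)$. At each point of~$B_s(x)$ where~$f>0$, the function~$u$ is harmonic for~$\bb$, so~$f$ is subharmonic. Multiplying this inequality by~$f$ and summing over~$V$, we get
\[
\Phi(r)\leq\sum\bb(e)f(y)\big(f(y')-f(y)\big)\leq\sum\bb(e)f(y')^2,
\]
where the sums run over the edges~$e=\{y,y'\}$ with~$y\in V$ and~$y'\notin V$. Each such edge is anchored, and~$B_{7\ell}(y')\subseteq B_{r+16\ell}(x)\setminus B_r(x)$. Since~$f$ vanishes on~$\mathcal C\cap B_s(x)$, the Cauchy--Schwarz inequality along the anchoring path yields
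\[
\bb(e)f(y')^2\leq C\ell^d\tau_0^{-1}\sum_{e'\ \mathrm{in}\ B_{7\ell}(y')}\bb(e')|\nabla f(e')|^2.
\]
Each edge~$e'$ is counted at most~$C\ell^d$ times, and~$C\tau_0^{-1}\leq\ell$. Therefore
\[
\Phi(r)\leq\ell^{2d+1}\big(\Phi(r+16\ell)-\Phi(r)\big).
\]
We can iterate this at least~$c\ell^{2d+2}$ times between~$r=\ell$ and~$r=s$. As~$\Phi(s)\leq CR^d$, we obtain~$\Phi(\ell)\leq CR^de^{-c\ell}$. Now~$\bb\geq R^{-3}$, the function~$f$ vanishes somewhere in~$B_\ell(x)$, and~$R$ is at most a fixed power of~$\ell$. Hence~$f\leq1$ in~$B_1(x)$, which is~\eqref{e.maxprinciple}.

\smallskip

\noindent\emph{Step 5.} The same argument applies to~$-u$. Together with~\eqref{e.osc}, it gives
\[
|\nabla u(e)|^2\leq C\ell^2+Cs^d\tau_0^{-1}\mathcal E(x)\qquad\mbox{for every }e\ni x.
\]
The energy of~$u$ in~$B_{3R}$ is at most~$CR^d$, because~$u=\ell_1$ outside~$\cu_R^\circ$. Thus $\sum_{x\in\cu_R}\mathcal E(x)\leq Cs^dR^d$, and~\eqref{e.unweighted} follows by summing over~$x$.
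\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.rate}]
We claim that, for some~$\alpha(d)\in(0,\frac1{24}]$ and all~$R\geq2$,
\begin{equation}\label{e.square.step}
\sigma_R\leq\sigma_{R^2}+CR^{-\alpha}.
\end{equation}
We may assume that~$R$ is large in terms of~$d$. Recall that~$N$ is a fixed power of~$L$, and let~$L$ be the largest integer for which~$N^{24}\leq R$. Then~$L\geq L_1$ and~$R\leq N^{25}$.

If~$\sigma_L<2L^{-\kappa}$, then~\eqref{e.subadd} gives~$\sigma_R\leq2L^{-\kappa}+dL/R$, which implies~\eqref{e.square.step}. Otherwise, let~$\delta:=R^{-1/12}$. We apply Lemma~\ref{l.elliptic} to~$\a\vee\delta$, and then Proposition~\ref{p.floor} at the scale~$R^2$, to get
\[
\sigma_R(\a)\leq\sigma_R(\a\vee\delta)\leq\sigma_{R^2}(\a\vee\delta)+CR^{-1/12}\leq\sigma_{R^2}(\a)+CR^{-1/24}.
\]
This proves~\eqref{e.square.step}. Summing it over the scales~$R,R^2,R^4,\dots$ yields~\eqref{e.rate}.

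By Lemma~\ref{l.conc}, a median of~$\nu(\cu_R)$ differs from~$\sigma_R$ by at most~$CR^{-1/2}$. The same lemma and~\eqref{e.rate} then give~\eqref{e.tail}.
\end{proof}

\section{Power laws at the threshold}\label{s.power}

\begin{proof}[Proof of Theorem~\ref{t.power}]
Let~$\alpha$ be as in Theorem~\ref{t.rate}, and put~$\beta:=\alpha/(2+\alpha)$.

\smallskip

\noindent\emph{Step 1.} The proof of~\eqref{e.holder}. Let~$w:=W_1(\m,\m')$, which we may assume to be positive. Couple the two fields optimally and independently on each edge. By~\eqref{e.lip} and~\eqref{e.rate},
\[
|\ahom(\m)-\ahom(\m')|\leq dR^2w+CR^{-\alpha}.
\]
Choose~$R=\lceil w^{-1/(2+\alpha)}\rceil$.

\smallskip

\noindent\emph{Step 2.} The proof of~\eqref{e.msd}. By~\eqref{e.massive} and~\eqref{e.rate}, with~$R=\lceil t^{1/(2+\alpha)}\rceil$,
\begin{equation}\label{e.massiverate}
\ahom_t-\ahom\leq Ct^{-\beta}.
\end{equation}
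The operator~$\mathcal L$ acts on square integrable stationary fields as a bounded, nonnegative, self-adjoint operator. Let~$\mathsf e$ be the spectral measure of the field~$\mathcal L\ell_1$. The variational definition of~$\ahom_t$ gives
\[
\ahom_t=\E[\a(e)]-\int\frac{d\mathsf e(\mu)}{\mu+t^{-1}},\qquad\mbox{so that}\qquad\ahom_t-\ahom=\int\frac{d\mathsf e(\mu)}{\mu(1+\mu t)}.
\]
The identity of De Masi, Ferrari, Goldstein and Wick~\cite{DFGW} for the mean square displacement of a reversible walk reads
\[
\E[(X_t\cdot e_1)^2]=2t\,\E[\a(e)]-2\int_0^t(t-t')\int e^{-\mu t'}\,d\mathsf e(\mu)\,dt'.
\]
By the symmetry of the coordinates, it follows that
\[
\frac{\E[|X_t|_2^2]}{2dt}-\ahom=\int\frac{1-e^{-\mu t}}{\mu^2t}\,d\mathsf e(\mu).
\]
Since~$0\leq(1-e^{-x})/x\leq2/(1+x)$ for~$x>0$, the right side lies between~$0$ and~$2(\ahom_t-\ahom)$. Now~\eqref{e.msd} follows from~\eqref{e.massiverate}.

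\smallskip

\noindent\emph{Step 3.} The Bernoulli case. We first recover the classical fact that $\ahom(p)=0$ for~$p<p_c$. If~$\ahom(p)>0$, then Theorem~\ref{t.criterion} applies for every large~$L$. By the Borel--Cantelli lemma, almost surely the events~$\U_\ell(0)$, with~$\ell=L^{7d^2}$, hold for all large~$L$. Consecutive values of~$\ell$ eventually differ by a factor less than four, so~(U2) connects each of the paths given by~(U1) to the next. Hence there is an infinite cluster, and~$p\geq p_c$.

By~\eqref{e.holder}, we conclude that~$\ahom(p)=0$ for every~$p\leq p_c$. The law $p\delta_1+(1-p)\delta_\ep$ is within~$W_1$-distance~$(p-p_c)_++\ep$ of the Bernoulli law with parameter~$\min(p,p_c)$. Thus~\eqref{e.twophase} follows from~\eqref{e.holder}. Finally, \eqref{e.critical} follows from~\eqref{e.rate} and~\eqref{e.msd}, since~$\ahom(p_c)=0$.
\end{proof}

\end{document}
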